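\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sI}{\mathsf I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\numberwithin{equation}{section}

\title[Clamped plates in every dimension]{The conjectures of Rayleigh and P\'olya--Szeg\H{o}\\ for clamped plates in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, the ball minimizes both the fundamental tone and the buckling load of a clamped plate among open sets of given volume. This settles Rayleigh's conjecture, previously known for $n\le5$, and the P\'olya--Szeg\H{o} conjecture, previously known for $n\le47$. Both are cases of one theorem: the ball minimizes the first clamped eigenvalue of $\Delta^2-\tau\Delta$ for every tension, and for every compression up to the buckling load of the ball. We determine the cases of equality and extend the inequalities to manifolds with nonnegative Ricci curvature and Euclidean volume growth. The proof is the same in all dimensions and uses no numerical estimates.
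\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $\Omega\subset\R^n$ be open with $0<|\Omega|<\infty$, and let $\Omega^*$ be a ball of the same volume. Let $H_0^2(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^2(\R^n)$. For $\tau\in\R$ put
\[
\Gamma(\Omega,\tau)=\inf_{0\ne U\in H_0^2(\Omega)}
\frac{\int(\Delta U)^2+\tau\int|\nabla U|^2}{\int U^2},
\qquad
\Lambda(\Omega)=\inf_{0\ne U\in H_0^2(\Omega)}
\frac{\int(\Delta U)^2}{\int|\nabla U|^2}.
\]
Then $\Gamma(\Omega):=\Gamma(\Omega,0)$ is the first eigenvalue of the vibrating clamped plate, and $\Lambda(\Omega)$ is its buckling load. The parameter $\tau$ describes tension if $\tau>0$ and compression if $\tau<0$.

Rayleigh \cite{Ra} conjectured in 1877 that the disk minimizes $\Gamma$ at given area. P\'olya and Szeg\H{o} \cite{PS} conjectured the same for $\Lambda$ in 1951. Both conjectures have long been studied in all dimensions. The main difficulty is that a first eigenfunction may change sign.

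\subsection*{Previous results}
Szeg\H{o} \cite{Sz} proved both inequalities under the assumption that the eigenfunction has one sign. Building on Talenti's two-ball method \cite{Ta}, Nadirashvili \cite{Na} proved Rayleigh's conjecture for $n=2$, and Ashbaugh and Benguria \cite{AB} proved it for $n=2,3$. See \cite{BL} for a simpler planar proof. Ashbaugh and Laugesen \cite{AL} obtained non-sharp bounds for both problems in all dimensions, and showed that the two-ball method cannot give Rayleigh's conjecture for $n\ge4$.

In 2026 Tang and Zhang \cite{TZ} announced a proof of the planar buckling conjecture. They insert a homogeneous function of $(U,|\nabla U|)$ into the Rayleigh quotient of the membrane. With this method, Dai, Sun and Zhang \cite{DSZ1} proved the buckling conjecture for $n\le47$, and showed that their calibration fails for every $n\ge48$. Suragan \cite{Su} and Dai, Sun and Zhang \cite{DSZ2} proved Rayleigh's conjecture for $n=4,5$, also by comparison with the membrane. The functional inequality used in \cite{Su} is shown there to be false for $n=6$.

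For $\tau>0$, Freitas and Leylekian \cite{FL} proved $\Gamma(\Omega,\tau)\ge\Gamma(\Omega^*,\tau)$ when the eigenfunction has one sign. Ashbaugh, Benguria and Mahadevan \cite{ABM} treated small compression in the plane.

\subsection*{Results}
A compact set $K$ has \emph{zero $H^2$ capacity} if there are $\varphi_j\in C_c^\infty(\R^n)$, each equal to $1$ near $K$, with $\|\varphi_j\|_{H^2}\to0$. We say that $\Omega$ is a \emph{ball up to zero capacity} if $\Omega\subset B$ for an open ball $B$ and every compact subset of $B\setminus\Omega$ has zero $H^2$ capacity. For $n\le3$ this means that $\Omega$ is a ball.

\begin{theorem}\label{thm:main}
For every $n\ge2$ and every open set $\Omega\subset\R^n$ of finite positive volume,
\[
\Gamma(\Omega)\ge\Gamma(\Omega^*)\qquad\text{and}\qquad
\Lambda(\Omega)\ge\Lambda(\Omega^*).
\]
In each inequality, equality holds if and only if $\Omega$ is a ball up to zero capacity.
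\end{theorem}

The first inequality is new for $n\ge6$ and the second for $n\ge48$. They are the cases $\tau=0$ and $\tau=-\Lambda(\Omega^*)$ of the next theorem, which to our knowledge is new in every dimension, including $n=2$.

\begin{theorem}\label{thm:tau}
Let $n$ and $\Omega$ be as above. For every $\tau\ge-\Lambda(\Omega^*)$,
\[
\Gamma(\Omega,\tau)\ge\Gamma(\Omega^*,\tau),
\]
with equality if and only if $\Omega$ is a ball up to zero capacity.
\end{theorem}

This is exactly the range in which $\Gamma(\Omega^*,\tau)\ge0$. The computations in \cite{ABF} indicate that the disk is no longer optimal under sufficiently large compression.

The proof also gives a Riemannian version. For $\tau=0$ and $n=2,3$, see Krist\'aly \cite{Kr} and Krist\'aly and Mondino \cite{KM}. Throughout, $B_r$ is the centered Euclidean ball of radius $r$.

\begin{theorem}\label{thm:ricci}
Let $\mathcal M$ be a complete noncompact Riemannian manifold of dimension $n\ge2$ with $\mathrm{Ric}\ge0$ and asymptotic volume ratio $\theta=\lim_{r\to\infty}|B^{\mathcal M}(x,r)|/|B_r|>0$. If $\Omega\subset\mathcal M$ is open and $|\Omega|=\theta|B_L|$ with $0<L<\infty$, then $\Lambda(\Omega)\ge\Lambda(B_L)$, and $\Gamma(\Omega,\tau)\ge\Gamma(B_L,\tau)$ for all $\tau\ge-\Lambda(B_L)$.
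\end{theorem}

\subsection*{The method}
For a trial function $U$ and an odd increasing function $g=G'$, put
\[
A=\nabla^2U+g(U)I,\qquad F=\tfrac12|\nabla U|^2+G(U).
\]
Then $\nabla F=A\nabla U$, and $\int|A|^2$ differs from $\int(\Delta U)^2$ only by terms of lower order. So the plate energy controls the perimeters of the level sets of $F$. Sign changes of $U$ cause no difficulty here.

The isoperimetric inequality produces weights that are constant on the level sets of $F$, and we must transfer them to the level sets of $|U|$. There are three such weights. Two are transferred by the Hardy--Littlewood inequality, which has the favorable sign both times. The third vanishes in the buckling problem, so that inequality is complete in Section~\ref{sec:hessian}. In the other cases the third weight is handled by a sharp Poincar\'e inequality with an arbitrarily rearranged coefficient (Sections~\ref{sec:g} and~\ref{sec:weighted}).

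The idea of symmetrizing a function of both $U$ and $|\nabla U|$ comes from \cite{TZ}, as developed in \cite{Su,DSZ1}. Our function $F$ is different from theirs. It has the form of a $P$-function in the sense of Payne and Weinberger (see \cite{Sp}), and $g$ is built from the distribution function of $U$. We do not pass through the membrane eigenvalue, and we make no claim about the plate--membrane comparisons of those papers in higher dimensions. Rearranging a diffusion coefficient along level sets, as in Section~\ref{sec:weighted}, goes back to Alvino and Trombetti \cite{AT}.

\subsection*{Conventions}
Since $\Gamma(s\Omega,\tau)=s^{-4}\Gamma(\Omega,s^2\tau)$ and $\Lambda(s\Omega)=s^{-2}\Lambda(\Omega)$, we assume from now on that
\[
|\Omega|=|B_1|.
\]
Put $V(r)=|B_r|$ and $S(r)=V'(r)=nV(r)/r$. Functions of $r$ are identified with radial functions on $\R^n$. For a $C^1$ function $h(r)$ with $h(0)=0$ we write
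\[
\Div h=h'+\frac{n-1}{r}h,\qquad\text{so that}\qquad
\int_{B_r}\Div h=h(r)S(r).
\]
We use the coarea formula, the lower semicontinuity of perimeter, and the isoperimetric inequality: $\Per(E)\ge S(r)$ if $|E|=V(r)$, with equality only for balls up to null sets. See \cite{Ma} for these facts.

\section{Radius functions}\label{sec:radius}

Let $D$ be a bounded open set with $|D|=V(R)$. In this section $f\ge0$ is a compactly supported Lipschitz function that vanishes almost everywhere outside $D$. The following lemma is standard; compare \cite{Ry}.

\begin{lemma}\label{lem:label}
Let $\nu$ be a finite measure on $D$ with the same null sets as Lebesgue measure. Let $T:[0,R]\to[0,\nu(D)]$ be an increasing homeomorphism, and define $s(t)$ by $T(s(t))=\nu\{f>t\}$. There is a measurable $\sigma:D\to[0,R]$ such that
\begin{enumerate}
\item[(a)] $\nu\{\sigma<r\}=T(r)$ for $0\le r\le R$;
\item[(b)] $\{f>t\}=\{\sigma<s(t)\}$ up to a null set, for each $t\ge0$;
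\item[(c)] $\sigma=s(f)$ almost everywhere on $\{\nabla f\ne0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $\sigma$ by
\[
T(\sigma(x))=\nu\{f>f(x)\}+\nu\{y\in D: f(y)=f(x),\ y_1<x_1\}.
\]
The right side is the measure of the set of points preceding $x$ in the lexicographic order of $(-f,x_1)$. Ties have measure zero, so it is uniformly distributed on $[0,\nu(D)]$. This gives (a). If $f(x)\le t$ then $\sigma(x)\ge s(t)$, and (b) follows by comparing measures. The second term vanishes unless $f(x)$ is one of the countably many values whose level set has positive measure. On those level sets $\nabla f=0$ almost everywhere, which gives (c).
\end{proof}

A \emph{radius function} on $D$ is a measurable $\sigma:D\to[0,R]$ with $|\{\sigma<r\}|=V(r)$ for all $r\le R$. Define $r_f(t)$ by $V(r_f(t))=|\{f>t\}|$. We say that $\sigma$ is \emph{adapted} to $f$ if (b) and (c) hold with $s=r_f$. Adapted radius functions exist by the lemma with $d\nu=dx$ and $T=V$.

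Let $\sigma$ be adapted to $f$. For $h\in C^1[0,R]$ with $h(0)=0$, the layer-cake and coarea formulas give
\begin{align}
\int_D f\,(\Div h)(\sigma)&=\int_0^\infty h(r_f(t))\,S(r_f(t))\,dt,\label{eq:cake}\\
\int_D h(\sigma)|\nabla f|&=\int_0^\infty h(r_f(t))\Per\{f>t\}\,dt.\label{eq:coarea}
\end{align}
Now let $h$ be any nondecreasing function on $[0,R]$ and let $\tilde\sigma$ be any radius function. Then $\int_Eh(\tilde\sigma)\ge\int_{B_r}h$ whenever $E\subset D$ and $|E|=V(r)$. Taking $E=\{f>t\}$ and integrating in $t$ gives the Hardy--Littlewood inequality
\begin{equation}\label{eq:HL}
\int_D f\,h(\tilde\sigma)\ge\int_D f\,h(\sigma).
\end{equation}

\section{The ball}\label{sec:ball}

Let $j_1<j_2<\cdots$ be the positive zeros of the Bessel function $J_{n/2}$. Fix
\[
\tau\ge-j_1^2 .
\]
We construct a radial clamped eigenfunction on $B_1$. The proof will show that it is a first eigenfunction, and that $\Lambda(B_1)=j_1^2$.

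Let $\sJ_d(r)$ be the multiple of $r^{1-d/2}J_{d/2-1}(r)$ with $\sJ_d(0)=1$, and let $\sI_d(r)=\sJ_d(ir)$. In $\R^n$ we have $\Delta\sJ_n=-\sJ_n$ and $\Delta\sI_n=\sI_n$. We use the classical formulas
\[
\sJ_n'=-\frac rn\sJ_{n+2},\qquad \sI_n'=\frac rn\sI_{n+2},\qquad
\sJ_{n+2}(r)=\prod_{l\ge1}\Bigl(1-\frac{r^2}{j_l^2}\Bigr).
\]
The function $\sJ_n$ decreases strictly on $[0,j_1]$ and, by interlacing, has a zero $j_0\in(0,j_1)$.

We choose $a>0$ and $b=\sqrt{a^2+\tau}\ge0$ such that
\begin{equation}\label{eq:root}
a^2\sJ_{n+2}(a)\sI_n(b)+b^2\sJ_n(a)\sI_{n+2}(b)=0.
\end{equation}
If $\tau=-j_1^2$, take $a=j_1$ and $b=0$. Otherwise let $a_0=\sqrt{\max(j_0^2,-\tau)}<j_1$. The left side of \eqref{eq:root} is positive at $a=a_0$, where its second term vanishes. It is negative at $a=j_1$, where its first term vanishes. So we can take a root $a\in(a_0,j_1)$, and then $b>0$. In both cases put
\[
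c=-\frac{\sJ_n(a)}{\sI_n(b)}>0,\qquad
u(r)=\sJ_n(ar)+c\,\sI_n(br),\qquad \gamma=a^2b^2.
\]
Then $(\Delta+a^2)(\Delta-b^2)u=0$, and so
\begin{equation}\label{eq:u}
\Delta^2u-\tau\Delta u=\gamma u,\qquad u(1)=u'(1)=0.
\end{equation}
Define
\[
w=-\frac{u'}r,\quad \chi=-\frac{w'}w,\quad \beta=\frac\chi r,\quad
k=\frac wu,\quad \kappa=\tau-\frac{(\Delta u)'}{u'},\quad \psi=r\kappa k.
\]

\begin{lemma}\label{lem:ball}
On $[0,1)$ these functions are smooth, $u$ and $w$ are positive, and:
\begin{enumerate}
\item[(i)] $\beta$ is positive and increasing; hence $\chi$ is nonnegative and increasing.
\item[(ii)] $\Div\chi=\kappa-\tau+\chi^2-2\beta$.
\item[(iii)] $k>\beta$ and $k'=rk(k-\beta)$; hence $k$ is increasing.
\end{enumerate}
If $\tau=-j_1^2$, then $\gamma=0$ and $\kappa\equiv0$. If $\tau>-j_1^2$, then:
\begin{enumerate}
\item[(iv)] $\kappa$ is positive, and $\kappa'>0$ on $(0,1)$.
\item[(v)] $\Div\psi=\gamma+\psi^2/\kappa$, $\ n\kappa(0)k(0)=\gamma$, and $\psi(r)\ge\gamma r/n$.
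\item[(vi)] $\log(r\kappa'/\kappa)$ is a convex function of $\log r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP$ be the class of power series in $r$ with nonnegative coefficients that converge on $[0,1)$. We have $w=X-Y$, where
\[
X=\frac{a^2}n\sJ_{n+2}(ar)>0,\qquad Y=\frac{cb^2}n\sI_{n+2}(br)\in\cP,
\]
and
\[
q:=\frac YX=\frac{cb^2}{a^2}\prod_{l\ge1}\frac{1+b^2r^2/j_l^2}{1-a^2r^2/j_l^2}\in\cP.
\]
If $b=0$ then $q\equiv0$. If $b>0$ then $q$ is strictly increasing, and $q(1)=1$ by \eqref{eq:root}. In both cases $w=X(1-q)>0$ on $[0,1)$, so $u>0$ there. Since $q$ is even,
\[
\beta=\sum_{l\ge1}\frac{2a^2}{j_l^2-a^2r^2}+\frac{q'/r}{1-q}\in\cP.
\]
Thus $\beta$ is positive and strictly increasing, which proves (i).

From $u'=-rw$ we get $(\Delta u)'=-rw''-(n+1)w'$. By the definition of $\kappa$, this says
\[
w''+\frac{n+1}rw'=-(\kappa-\tau)w.
\]
Therefore $\chi'=\kappa-\tau-(n+1)\beta+\chi^2$, which is (ii).

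We have $w'=\beta u'$ and $w(1)=u(1)=0$. Hence $w(r)=\int_r^1\beta\,|u'|>\beta(r)u(r)$. Also $k'/k=w'/w-u'/u=r(k-\beta)$. This proves (iii).

Since $(\Delta u)'=r(a^2X+b^2Y)$ and $\tau=b^2-a^2$,
\[
\kappa=\frac{b^2X+a^2Y}{X-Y}=\frac{b^2+a^2q}{1-q}.
\]
This gives $\kappa\equiv0$ if $b=0$, and (iv) if $b>0$. Assume $b>0$ from now on.

Put $z=\kappa w=b^2X+a^2Y$. Then $rz=(\Delta u)'-\tau u'$, so \eqref{eq:u} reads
\begin{equation}\label{eq:z}
\Div(rz)=rz'+nz=\gamma u.
\end{equation}
As $\psi=rz/u$, we get $\Div\psi=\gamma+r^2zw/u^2=\gamma+\psi^2/\kappa$. At $r=0$, \eqref{eq:z} gives $n\kappa(0)k(0)=\gamma$. Since $\kappa k$ is increasing, $\psi\ge\gamma r/n$. This proves (v).

For (vi), call a positive function \emph{geometrically convex} if its logarithm is convex in $\log r$. Products of such functions have the same property. So does every nonzero element of $\cP$, by H\"older's inequality. For $\alpha\ge\delta>0$, the series
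\begin{equation}\label{eq:series}
\frac1{(1-\alpha x)(1+\delta x)}=\sum_{m\ge0}\frac{\alpha^{m+1}-(-\delta)^{m+1}}{\alpha+\delta}\,x^m
\end{equation}
has nonnegative coefficients. Now
\[
\frac{r\kappa'}\kappa=\frac{(a^2+b^2)\,rq'}{(1-q)(b^2+a^2q)}
=(a^2+b^2)\cdot\frac{rq'}q\cdot\frac Y{1-q}\cdot\frac1z.
\]
If $b\ge a$, the middle expression lies in $\cP$, by \eqref{eq:series} with $x=q$. If $b<a$, we use the last expression. Here $Y/(1-q)\in\cP$, and by \eqref{eq:series} with $x=r^2/j_l^2$,
\[
\frac{rq'}q=\sum_{l\ge1}\frac{2(a^2+b^2)j_l^2r^2}{(j_l^2-a^2r^2)(j_l^2+b^2r^2)}\in\cP.
\]
Finally, \eqref{eq:z} shows that $-rz'/z=n-\gamma/(\kappa k)$ is increasing, so $1/z$ is geometrically convex. This proves (vi).
\end{proof}

\section{An inequality for the Hessian, and the buckling load}\label{sec:hessian}

In Sections \ref{sec:hessian}--\ref{sec:weighted} we fix a real function $0\ne U\in C_c^\infty(\Omega)$. Put
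\[
D=\{U\ne0\},\qquad |D|=V(R),\qquad P=|\nabla U|,\qquad M=\max|U|.
\]
The open set $\Omega\setminus\supp U$ is nonempty, so $R<1$. All functions in Lemma~\ref{lem:ball} are therefore smooth on $[0,R]$. Both $\nabla U$ and $\nabla^2U$ vanish almost everywhere outside $D$. For $0\le t\le M$ put
\[
D_t=\{|U|>t\},\qquad \mu(t)=|D_t|=V(r(t)),\qquad
\Phi(t)=\int_{\{|U|=t\}}P\,d\mathcal H^{n-1}.
\]
Let $\rho$ be a radius function adapted to $|U|$.

Call $g:[0,M]\to\R$ \emph{admissible} if it is Lipschitz and nondecreasing, $g(0)=0$, and $g>0$ on $(0,M]$. Extend $g$ by a constant to $[M,\infty)$, and then as an odd function to $\R$. Put
\[
G(t)=\int_0^tg,\qquad A=\nabla^2U+g(U)I,\qquad F=\tfrac12P^2+G(U).
\]
The function $G$ is even and strictly increasing on $[0,\infty)$, so $\rho$ is also adapted to $G(U)$. The function $F$ is nonnegative, $C^1$ and compactly supported. Let $\sigma$ be a radius function on $D$ adapted to $F$.

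Write $|A|$ for the Frobenius norm and $\|A\|$ for the operator norm. Define $\cR=\cR_1+\cR_2$, where
\[
\cR_1=\int\bigl(|A|^2-\|A\|^2\bigr),\qquad
\cR_2=2\int_0^\infty\chi(r_F(t))\bigl[\Per\{F>t\}-S(r_F(t))\bigr]dt.
\]
Both terms are nonnegative, the second by the isoperimetric inequality. We keep them only to treat the case of equality.

\begin{proposition}\label{prop:hessian}
For every admissible $g$,
\begin{equation}\label{eq:hessian}
\begin{split}
\int(\Delta U)^2+\tau\int P^2\ \ge{}&
\int_D\kappa(\sigma)P^2+2\int_DG(U)\bigl[\kappa(\sigma)-\kappa(\rho)\bigr]\\
&+2\int_0^M\bigl[g'(t)-\beta(r(t))\bigr]\bigl[\Phi(t)-n\mu(t)g(t)\bigr]dt+\cR.
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Integration by parts gives $\int(\Delta U)^2=\int|\nabla^2U|^2$ and $\int g(U)\Delta U=-\int g'(U)P^2$. Expanding $|A|^2$, we obtain
\begin{equation}\label{eq:bochner}
\int(\Delta U)^2=\int|A|^2+2\int g'(U)P^2-n\int g(U)^2.
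\end{equation}
Since $\nabla F=A\nabla U$ and $\chi\ge0$, we have on $D$
\[
\|A\|^2\ge2\chi(\sigma)\|A\|P-\chi(\sigma)^2P^2\ge2\chi(\sigma)|\nabla F|-\chi(\sigma)^2P^2.
\]
By \eqref{eq:cake} and \eqref{eq:coarea},
\[
\int_D2\chi(\sigma)|\nabla F|=\int_D2F\,(\Div\chi)(\sigma)+\cR_2.
\]
Insert Lemma~\ref{lem:ball}(ii) and $2F=P^2+2G$, where $G$ stands for $G(U)$. The terms $\chi(\sigma)^2P^2$ cancel, and we get
\[
\int|A|^2-\cR\ge\int_D\Bigl\{\bigl[\kappa(\sigma)-\tau\bigr](P^2+2G)+2G\chi(\sigma)^2-4F\beta(\sigma)\Bigr\}.
\]
The functions $\chi^2$ and $\beta$ are increasing, $\rho$ is adapted to $G$, and $\sigma$ is adapted to $F$. Hence \eqref{eq:HL} gives
\[
\int_DG\chi(\sigma)^2\ge\int_DG\chi(\rho)^2,\qquad
\int_DF\beta(\sigma)\le\int_DF\beta(\rho).
\]
So we may replace $\sigma$ by $\rho$ in the last two terms. Using $4F=2P^2+4G$ and Lemma~\ref{lem:ball}(ii) again, we find
\begin{equation}\label{eq:A}
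\begin{split}
\int|A|^2-\cR\ge\int_D\Bigl\{&\bigl[\kappa(\sigma)-\tau\bigr]P^2+2G\bigl[\kappa(\sigma)-\kappa(\rho)\bigr]\\
&+2G\,(\Div\chi)(\rho)-2\beta(\rho)P^2\Bigr\}.
\end{split}
\end{equation}
Since $\chi S=nV\beta$, the coarea and layer-cake formulas give
\begin{align*}
\int g'(U)P^2&=\int_0^Mg'\Phi\,dt,&
\int_D\beta(\rho)P^2&=\int_0^M\beta(r(t))\,\Phi\,dt,\\
n\int g(U)^2&=2\int_0^Mg'\,n\mu g\,dt,&
\int_DG\,(\Div\chi)(\rho)&=\int_0^M\beta(r(t))\,n\mu g\,dt.
\end{align*}
Substituting these into \eqref{eq:bochner} and \eqref{eq:A} proves \eqref{eq:hessian}.
\end{proof}

\begin{proof}[Proof of the buckling inequality]
Take $\tau=-j_1^2$, so that $\kappa\equiv0$. Take for $g$ the admissible function
\begin{equation}\label{eq:g0}
g_0(t)=\int_0^t\beta(r(s))\,ds.
\end{equation}
All terms on the right of \eqref{eq:hessian} vanish except $\cR\ge0$. Hence $\int(\Delta U)^2\ge j_1^2\int|\nabla U|^2$, and $\Lambda(\Omega)\ge j_1^2$ by density. By \eqref{eq:u}, the function $u\in H_0^2(B_1)$ has buckling quotient $j_1^2$. Therefore $\Lambda(\Omega)\ge j_1^2=\Lambda(B_1)$.
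\end{proof}

For orientation, consider $U=u$ on $B_1$. Then $g_0(u)=w=-u'/r$, so $A$ vanishes on tangential directions, and its radial entry is $\chi P$. Also $\sigma=\rho=|x|$. Every step above is then an equality.

\section{The choice of $g$}\label{sec:g}

When $\kappa\not\equiv0$ we need the second term on the right of \eqref{eq:hessian} to be large enough. The function \eqref{eq:g0} satisfies $g_0(t)\ge\beta(0)t$, whereas we shall need the larger slope $k(0)$. This can be arranged at no cost.

\begin{lemma}\label{lem:g}
There is an admissible $g$ such that $g(t)\ge k(0)t$ on $[0,M]$ and
\[
\bigl[g'(t)-\beta(r(t))\bigr]\bigl[\Phi(t)-n\mu(t)g(t)\bigr]\ge0\qquad\text{for a.e. }t\in(0,M).
\]
\end{lemma}

\begin{proof}
With $g_0$ as in \eqref{eq:g0}, put
\[
h(t)=t\,k(r(t))-g_0(t),\qquad e(t)=\sup_{0\le s\le t}h(s),\qquad g=g_0+e.
\]
The function $k(r(t))$ is nonincreasing and at most $k(R)$. Thus $h(t)-h(s)\le k(R)(t-s)$ for $s<t$. It follows that $e$ is Lipschitz and nondecreasing, with $e(0)=0$. So $g$ is admissible, and $g(t)\ge t\,k(r(t))\ge k(0)t$.

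We have $g'-\beta(r(t))=e'\ge0$ almost everywhere. It remains to show that $\Phi\ge n\mu g$ almost everywhere on $\{e'>0\}$.

Apply the Cauchy--Schwarz inequality to the integral of $P$ over $D_t\setminus D_{t+\varepsilon}$, and let $\varepsilon\to0$. This gives $\Per(D_t)^2\le-\mu'(t)\Phi(t)$ for almost every $t\in(0,M)$. Since $\Per(D_t)\ge S(r(t))$ and $-\mu'=S(r(t))|r'(t)|$, we obtain
\begin{equation}\label{eq:flux}
n\mu(t)\le r(t)\,|r'(t)|\,\Phi(t).
\end{equation}
Let $t$ be a point where \eqref{eq:flux} holds, $r$ and $e$ are differentiable, $g_0'(t)=\beta(r(t))$, and $e'(t)>0$. Then $h$ is differentiable at $t$. If $h(t)<e(t)$, then $e$ would be constant just to the right of $t$. Hence $h(t)=e(t)$, that is, $g(t)=t\,k(r(t))$. The nonnegative function $e-h$ has a minimum at $t$. By Lemma~\ref{lem:ball}(iii), with $k$, $k'$ and $\beta$ evaluated at $r(t)$,
\[
0<e'(t)=h'(t)=k-\beta-t\,k'\,|r'(t)|=(k-\beta)\bigl(1-r(t)\,|r'(t)|\,g(t)\bigr).
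\]
Thus $r|r'|g<1$ at $t$. Multiplying \eqref{eq:flux} by $g(t)$ gives $n\mu g\le\Phi$.
\end{proof}

\section{A Poincar\'e inequality with a rearranged coefficient}\label{sec:weighted}

In the next two lemmas $\tau>-j_1^2$, and $\sigma$ is an arbitrary radius function on $D$. Put
\[
d\nu=\frac{dx}{\kappa(\sigma)},\qquad T(r)=\int_{B_r}\frac1\kappa,
\]
so that $\nu(D)=T(R)$. Besides its volume radius $r(t)$, we give the set $D_t$ a second radius $s(t)$, defined by
\[
T(s(t))=\nu(D_t).
\]
Since $1/\kappa$ is positive and decreasing, $0<s(t)\le r(t)$ for $0\le t<M$.

The first lemma bounds the loss in the Poincar\'e inequality in terms of the ratio $s/r$. The second bounds a compensating gain in terms of the same ratio.

\begin{lemma}\label{lem:loss}
We have
\[
\int_D\kappa(\sigma)P^2\ge\gamma\int_0^M2t\,\mu(t)\,\frac{s(t)}{r(t)}\,dt.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:label} to $f=|U|$ with this $\nu$ and $T$, and call the resulting function $\xi$. Completing the square, as in Picone's identity, gives
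\[
\kappa(\sigma)P^2\ge2\psi(\xi)|U|P-\frac{\psi(\xi)^2U^2}{\kappa(\sigma)}.
\]
Write $r=r(t)$ and $s=s(t)$. By Lemma~\ref{lem:label}(c), the coarea formula and the isoperimetric inequality,
\[
\int_D2\psi(\xi)|U|P=\int_0^M2t\,\psi(s)\Per(D_t)\,dt\ge\int_0^M2t\,\psi(s)S(r)\,dt.
\]
By Lemma~\ref{lem:label}(a),(b) and Lemma~\ref{lem:ball}(v),
\[
\int_D\psi(\xi)^2U^2\,d\nu=\int_0^M2t\Bigl(\int_{B_s}\frac{\psi^2}\kappa\Bigr)dt
=\int_0^M2t\bigl[\psi(s)S(s)-\gamma V(s)\bigr]dt.
\]
Subtract these two formulas. Since $s\le r$ and $\psi(s)\ge\gamma s/n$,
\[
\psi(s)\bigl[S(r)-S(s)\bigr]+\gamma V(s)\ge\frac{\gamma s}nS(r)=\gamma\,\mu(t)\,\frac sr.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gain}
For $0\le t<M$,
\[
\int_{D_t}\kappa(\sigma)-\int_{B_{r(t)}}\kappa\ \ge\ n\kappa(0)\,\mu(t)\log\frac{r(t)}{s(t)}.
\]
\end{lemma}

\begin{proof}
We use the volume $v=V(r)$ as the variable. Put
\[
K(V(r))=\kappa(r),\qquad \ell=\frac{K'}K>0,\qquad \Theta(v)=\int_0^v\frac1K.
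\]
Then $v\ell(v)=r\kappa'/(n\kappa)$. By Lemma~\ref{lem:ball}(vi), both $\log(v\ell)$ and $\log\ell$ are convex in $\log v$. Also $v\ell(v)\to0$ as $v\to0$. Consequently
\begin{gather}
\ell(v)\le\max\{\ell(v_1),\ell(v_2)\}\quad\text{for }0<v_1\le v\le v_2,\label{eq:quasi}\\
v\ell(v)\text{ is nondecreasing}.\label{eq:mono}
\end{gather}
Let $m=\mu(t)$ and $y=V(s(t))$, so that $\nu(D_t)=\Theta(y)$. We must show that the left side in the lemma is at least $K(0)\,m\log(m/y)$.

\emph{Step 1: reduction to a shell.}
For $0\le p\le|D|-m$ let $E_p=\{p<V(\sigma)<p+m\}$. Then $|E_p|=m$. Put
\[
L(p)=\nu(E_p)=\int_p^{p+m}\frac1K,\qquad
N(p)=\int_{E_p}\kappa(\sigma)=\int_p^{p+m}K.
\]
Since $1/K$ is decreasing, $L(|D|-m)\le\nu(D_t)\le L(0)$. Choose $p_0$ with $L(p_0)=\nu(D_t)$, and put $K_0=K(p_0)$ and $K_1=K(p_0+m)$. The function
\[
\kappa(\sigma)+\frac{K_0K_1}{\kappa(\sigma)}-K_0-K_1
=\frac{(\kappa(\sigma)-K_0)(\kappa(\sigma)-K_1)}{\kappa(\sigma)}
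\]
is nonpositive on $E_{p_0}$ and nonnegative on the rest of $D$. So its integral over $D_t$ is at least its integral over $E_{p_0}$. These two sets have the same volume and the same $\nu$-measure. Hence
\[
\int_{D_t}\kappa(\sigma)-\int_{B_{r(t)}}\kappa\ge N(p_0)-N(0).
\]

\emph{Step 2: sliding the shell.}
Put $Q(p)=K(p)K(p+m)L(p)$. For $p>0$, \eqref{eq:quasi} gives
\[
0\le-L'(p)=\int_p^{p+m}\frac\ell K\le\bigl[\ell(p)+\ell(p+m)\bigr]L(p).
\]
Thus $Q'\ge0$, and $Q(p)\ge Q(0)=K(0)K(m)\Theta(m)$. Moreover,
\[
N'(p)=K(p+m)-K(p)=-Q(p)\,\frac{L'(p)}{L(p)}.
\]
Integrating from $0$ to $p_0$, we get
\[
N(p_0)-N(0)\ge K(0)K(m)\Theta(m)\log\frac{\Theta(m)}{\Theta(y)}.
\]

\emph{Step 3: return to volumes.}
By \eqref{eq:mono}, the ratio $K(v)/K(\lambda v)$ is nondecreasing in $v$ for each $\lambda\in(0,1)$. So is its integral over $\lambda\in(0,1)$, which equals $K(v)\Theta(v)/v$. Therefore
\[
\log\frac{\Theta(m)}{\Theta(y)}=\int_y^m\frac{v}{K(v)\Theta(v)}\,\frac{dv}v
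\ge\frac m{K(m)\Theta(m)}\log\frac my.
\]
Combining the three steps proves the lemma.
\end{proof}

\begin{proposition}\label{prop:final}
Let $\tau\ge-j_1^2$, and let $\cR\ge0$ be the remainder associated with the function $g$ of Lemma~\ref{lem:g}. Then
\begin{equation}\label{eq:final}
\int(\Delta U)^2+\tau\int|\nabla U|^2\ge\gamma\int U^2+\cR.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:g}, the third term on the right of \eqref{eq:hessian} is nonnegative. If $\tau=-j_1^2$, then $\kappa\equiv0$ and $\gamma=0$, and we are done.

Let $\tau>-j_1^2$. By Lemma~\ref{lem:gain}, the bound $g(t)\ge k(0)t$, and the identity $n\kappa(0)k(0)=\gamma$,
\begin{align*}
2\int_DG(U)\bigl[\kappa(\sigma)-\kappa(\rho)\bigr]
&=\int_0^M2g(t)\Bigl(\int_{D_t}\kappa(\sigma)-\int_{B_{r(t)}}\kappa\Bigr)dt\\
&\ge\gamma\int_0^M2t\,\mu(t)\log\frac{r(t)}{s(t)}\,dt.
\end{align*}
Add Lemma~\ref{lem:loss}. Since $x-\log x\ge1$ for $x>0$, the sum of the first two terms on the right of \eqref{eq:hessian} is at least
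\[
\gamma\int_0^M2t\,\mu(t)\Bigl(\frac sr-\log\frac sr\Bigr)dt
\ge\gamma\int_0^M2t\,\mu(t)\,dt=\gamma\int U^2.\qedhere
\]
\end{proof}

By density, \eqref{eq:final} gives $\Gamma(\Omega,\tau)\ge\gamma$. This applies in particular to $B_1$, where $u$ has quotient $\gamma$ by \eqref{eq:u}. Hence
\[
\Gamma(\Omega,\tau)\ge\gamma=\Gamma(B_1,\tau)\qquad\text{for all }\tau\ge-j_1^2=-\Lambda(B_1).
\]
This proves the inequality in Theorem~\ref{thm:tau}. The case $\tau=0$ is Rayleigh's conjecture.

\section{The cases of equality}

Since $|\Omega|<\infty$, the embeddings $H_0^2(\Omega)\subset H_0^1(\Omega)\subset L^2(\Omega)$ are compact. So the infima defining $\Gamma(\Omega,\tau)$ and $\Lambda(\Omega)$ are attained. In particular, $\Lambda(\Omega)=j_1^2$ if and only if $\Gamma(\Omega,-j_1^2)=0$. It therefore suffices to treat equality in Theorem~\ref{thm:tau}.

Suppose that $\Gamma(\Omega,\tau)=\gamma$, and let $U$ now be any minimizer. It solves an elliptic equation with constant coefficients, so it is real analytic in $\Omega$. Its restriction to a component $\Omega'$ lies in $H_0^1(\Omega')$, and so is not a nonzero constant. Thus $\{|U|=t\}$ is a null set for every $t>0$. In particular $|U|<M:=\|U\|_\infty\in(0,\infty]$ almost everywhere.

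\medskip
\emph{Step 1. There is a continuous function $G$ on $[0,M)$, with $G(0)=0$ and $G>0$ elsewhere, such that almost every superlevel set of $F=\frac12|\nabla U|^2+G(|U|)$ at a positive level is a ball or empty, up to a null set.}

Take $0\ne U_j\in C_c^\infty(\Omega)$ with $U_j\to U$ in $H^2$ and $(U_j,\nabla U_j)\to(U,\nabla U)$ almost everywhere. Let $g_j,G_j,A_j,F_j,\cR^{(j)}$ be the objects associated with $U_j$ in Proposition~\ref{prop:final}. By \eqref{eq:final}, $\cR^{(j)}\to0$.

Every eigenvalue of $A_j$ has modulus at least $|g_j(U_j)|-|\nabla^2U_j|$. Since $n\ge2$,
\[
|A_j|^2-\|A_j\|^2\ge\bigl(|g_j(U_j)|-|\nabla^2U_j|\bigr)_+^2.
\]
Hence $g_j(U_j)$ is bounded in $L^2$, and $g_j(t)^2\,|\{|U_j|>t\}|\le C$. For $0<t<M$ we have $\liminf_j|\{|U_j|>t\}|>0$, so the sequence $g_j(t)$ is bounded. The functions $G_j$ are therefore uniformly Lipschitz on compact subsets of $[0,M)$. Along a subsequence they converge locally uniformly to a function $G$ with $G(0)=0$ and $G(t)\ge k(0)t^2/2$. Then $F_j\to F$ almost everywhere.

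For all but countably many $t>0$, the indicator of $\{F_j>t\}\subset\Omega$ converges in $L^1$ to that of $\{F>t\}$. We know that $\cR_2^{(j)}\to0$ and $\chi(r)\ge\beta(0)r$. Fatou's lemma and the lower semicontinuity of perimeter give $\Per\{F>t\}\le S(r_F(t))$ for almost every $t>0$ with $r_F(t)>0$. These sets are balls, by the equality case of the isoperimetric inequality.

\medskip
\emph{Step 2. $\Omega$ is contained in a unit ball.}

Up to null sets, $\{U\ne0\}=\{F>0\}$ is an increasing union of balls. So it is a ball $B$, of radius at most $1$. If the radius were less than $1$, then $U$ would be a minimizer on the concentric unit ball. It would be analytic there and vanish on an open subset, which is impossible. Hence $|B|=|\Omega|$, and $\Omega=B$ up to a null set. As $\Omega$ is open, $\Omega\subset B$. We translate so that $B=B_1$. Then $U$ is a minimizer on $B_1$.

\medskip
\emph{Step 3. Every minimizer on $B_1$ is a multiple of $u$.}

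Minimizers on $B_1$ are smooth up to the boundary. A radial minimizer is a combination of $\sJ_n(ar)$ and $\sI_n(br)$ that vanishes at $r=1$, so it is a multiple of $u$.

Suppose there is a nonradial minimizer. By separation of variables there are $l\ge1$ and $f\not\equiv0$ such that $f(r)Z(x/r)$ is a minimizer for every nonzero spherical harmonic $Z$ of degree $l$. Take $Z=\operatorname{Re}(x_1+ix_2)^l$, and apply Step~1 to this minimizer on $B_1$. The resulting $F$ satisfies $F(-x)=F(x)$, so its superlevel balls are centered at $0$. Thus $F$ is radial almost everywhere. Near $\partial B_1$ it is continuous, and hence radial everywhere.

On the $(x_1,x_2)$-plane, with polar angle $\vartheta$, the minimizer equals $f(r)\cos l\vartheta$. Its gradient is tangent to that plane, by symmetry. So $2F\ge f'(r)^2$ at $\vartheta=0$, while $2F=l^2f(r)^2/r^2$ at $\vartheta=\pi/(2l)$. Therefore $|f'|\le l|f|/r$ near $r=1$. Since $f(1)=0$, Gronwall's inequality gives $f=0$ near $r=1$. By analyticity $f\equiv0$, a contradiction.

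\medskip
\emph{Step 4. Capacity.}

This step is standard; compare \cite[Section~5.2]{Su}. By Steps 2 and 3 there are $U_j\in C_c^\infty(\Omega)$ with $U_j\to u$ in $H^2(B_1)$. Let $K\subset B_1\setminus\Omega$ be compact, and let $\zeta\in C_c^\infty(B_1)$ equal $1$ near $K$. The functions $\zeta(u-U_j)/u$ equal $1$ near $K$ and tend to $0$ in $H^2$. So $\Omega$ is a ball up to zero capacity.

Conversely, suppose $\Omega\subset B_1$ and every compact subset of $B_1\setminus\Omega$ has zero capacity. Given $W\in C_c^\infty(B_1)$, take $\varphi_j$ as in the definition, for $K=\supp W\setminus\Omega$. Then $(1-\varphi_j)W$ lies in $C_c^\infty(\Omega)$ and tends to $W$ in $H^2$. Hence $H_0^2(\Omega)=H_0^2(B_1)$, and equality holds. This completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:tau}.\qed

\section{Nonnegative Ricci curvature}

\begin{proof}[Proof of Theorem~\ref{thm:ricci}]
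Rescale the metric so that $L=1$. Brendle \cite{Br} proved that
\[
\Per(E)\ge n\bigl(\theta|B_1|\bigr)^{1/n}|E|^{(n-1)/n}
\]
for compact domains $E\subset\mathcal M$ with smooth boundary. By approximation this holds for all bounded sets of finite perimeter. Divide both the volume measure and the surface measure by $\theta$. This does not change the Rayleigh quotients. With these measures, $|\Omega|=V(1)$, and $\Per(E)\ge S(r)$ for bounded sets with $|E|=V(r)$.

Sections \ref{sec:radius} and \ref{sec:hessian}--\ref{sec:weighted} now apply, with the same Euclidean radial functions, after two changes. In Lemma~\ref{lem:label}, break ties by the distance to a fixed point instead of by $x_1$. In \eqref{eq:bochner}, replace ``$=$'' by ``$\ge$'', since Bochner's formula gives
\[
\int(\Delta U)^2=\int|\nabla^2U|^2+\int\mathrm{Ric}(\nabla U,\nabla U)\ge\int|\nabla^2U|^2.
\]
Thus \eqref{eq:final} holds for all $0\ne U\in C_c^\infty(\Omega)$ and all $\tau\ge-j_1^2$. This gives the bound for $\Gamma(\Omega,\tau)$, and the case $\tau=-j_1^2$ gives the bound for $\Lambda(\Omega)$.
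\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} A. Alvino and G. Trombetti, \emph{Sulle migliori costanti di maggiorazione per una classe di equazioni ellittiche degeneri}, Ricerche Mat. 27 (1978), 413--428.

\bibitem{ABF} P. R. S. Antunes, D. Buoso and P. Freitas, \emph{On the behaviour of clamped plates under large compression}, arXiv:1907.05052.

\bibitem{AB} M. S. Ashbaugh and R. D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. 78 (1995), 1--17.

\bibitem{ABM} M. S. Ashbaugh, R. D. Benguria and R. Mahadevan, \emph{A sharp lower bound for the first eigenvalue of the vibrating clamped plate under compression}, preprint, 2018.

\bibitem{AL} M. S. Ashbaugh and R. S. Laugesen, \emph{Fundamental tones and buckling loads of clamped plates}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 23 (1996), 383--402.

\bibitem{Br} S. Brendle, \emph{Sobolev inequalities in manifolds with nonnegative curvature}, Comm. Pure Appl. Math. 76 (2023), 2192--2218.

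\bibitem{BL} D. Bucur and R. S. Laugesen, \emph{Rayleigh's conjecture for vibrating plates: simpler planar proof and nonlinear extensions}, arXiv:2610.29840.

\bibitem{DSZ1} G. Dai, Y. Sun and Y. Zhang, \emph{Proof of the P\'olya--Szeg\H{o} conjecture up to dimension $47$}, arXiv:2611.15243.

\bibitem{DSZ2} G. Dai, Y. Sun and Y. Zhang, \emph{Rayleigh's conjecture for clamped plates in dimensions four and five}, arXiv:2611.29957.

\bibitem{FL} P. Freitas and R. Leylekian, \emph{Extremal problems for clamped plates under tension}, arXiv:2507.07040.

\bibitem{Kr} A. Krist\'aly, \emph{Lord Rayleigh's conjecture for vibrating clamped plates in positively curved spaces}, arXiv:2204.11455.

\bibitem{KM} A. Krist\'aly and A. Mondino, \emph{Principal frequency of clamped plates on $\mathsf{RCD}(0,N)$ spaces: sharpness, rigidity and stability}, arXiv:2409.04337.

\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

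\bibitem{Na} N. S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. 129 (1995), 1--10.

\bibitem{PS} G. P\'olya and G. Szeg\H{o}, \emph{Isoperimetric Inequalities in Mathematical Physics}, Princeton University Press, 1951.

\bibitem{Ra} Lord Rayleigh, \emph{The Theory of Sound}, Vol.~I, Macmillan, 1877.

\bibitem{Ry} J. V. Ryff, \emph{Measure preserving transformations and rearrangements}, J. Math. Anal. Appl. 31 (1970), 449--458.

\bibitem{Sp} R. Sperb, \emph{Maximum Principles and Their Applications}, Academic Press, 1981.

\bibitem{Su} D. Suragan, \emph{Rayleigh's conjecture in dimensions four and five}, arXiv:2611.11250.

\bibitem{Sz} G. Szeg\H{o}, \emph{On membranes and plates}, Proc. Nat. Acad. Sci. U.S.A. 36 (1950), 210--216.

\bibitem{Ta} G. Talenti, \emph{On the first eigenvalue of the clamped plate}, Ann. Mat. Pura Appl. (4) 129 (1981), 265--280.

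\bibitem{TZ} Tang and Zhang, \emph{Proof of the planar P\'olya--Szeg\H{o} buckling conjecture}, preprint, clopen.solutions, 2026; as described in \cite{DSZ1,Su}.

\end{thebibliography}
\end{document}
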